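\documentclass[11pt, reqno]{amsart}
\usepackage{geometry, amsmath, amssymb, amsthm}
\usepackage[parfill]{parskip}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\del}{\partial}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\var}{var}

\begin{document}

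\title{Higher-dimensional contact manifolds with prescribed Stein fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For all integers $n\geq 3$ and $k\geq 1$, we find a contact manifold of dimension $2n-1$ with exactly $k$ Stein fillings up to diffeomorphism.
More generally, in these dimensions any finitely many almost Stein fillings of a simply connected almost contact manifold with $c_1=0$ form, up to homology and intersection form, the complete list of Stein fillings of some contact structure.
\end{abstract}

\subjclass[2020]{Primary 57R17; Secondary 53D37, 57R65}

\maketitle

\section{Introduction}

Which collections of manifolds occur as the Stein fillings of a single contact manifold?
In dimension $3$ many complete lists are known.
McDuff \cite{Mc90} found a lens space with exactly two fillings, Lisca \cite{Lis} treated the standard contact structures on all lens spaces, and Wendl \cite{Wen} reduced the problem for planar open books to one about factorizations of the monodromy.

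In higher dimensions the known results are of two kinds.
The first are uniqueness theorems.
They begin with the theorem of Eliashberg, Floer and McDuff \cite{Mc91} on the standard sphere, and cover boundaries of subcritical domains \cite{BGZ}, of cotangent bundles of tori \cite{BGM, GKZ}, and of certain divisor complements in projective space \cite{Zh26}.
Building on work of Lazarev \cite{LazFlex}, Zhou \cite{ZhVan, ZhInt} proved that all Stein fillings of the boundary of a flexible Weinstein domain with $c_1=0$ have the same cohomology groups and intersection form.
Results of the second kind are lower bounds.
Oba \cite{Oba} gave contact manifolds with infinitely many Stein fillings in dimensions $7, 11, 15, \dots$, and Zhou \cite{ZhInf} did so in the remaining dimensions.
Lazarev \cite{LazMax} showed that any finitely many topologically admissible fillings fill a common contact structure.
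These constructions do not say which other fillings exist.
To our knowledge, no contact manifold of dimension at least $5$ was known to have more than one, but only finitely many, Stein fillings up to diffeomorphism.

We show that every finite list occurs.
An \textit{almost Stein filling} of an almost contact $(2n-1)$-manifold $(M,\eta)$ is a compact almost complex $2n$-manifold, built from handles of index at most $n$, whose boundary is isomorphic to $(M,\eta)$ up to homotopy of $\eta$.
Two fillings are \textit{homologically equivalent} if they have isomorphic integral homology groups and isomorphic intersection forms.

\begin{theorem}\label{main theorem}
Let $n\geq 3$, and let $(M,\eta)$ be a closed simply connected almost contact $(2n-1)$-manifold with $c_1(\eta)=0$.
For any almost Stein fillings $W_1,\dots,W_k$ of $(M,\eta)$, $k\geq1$, there is a contact structure $\xi$ homotopic to $\eta$ such that:
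\begin{enumerate}
\item each $W_i$ has a Stein structure, homotopic to its almost complex structure, which fills $(M,\xi)$;
\item every Stein filling of $(M,\xi)$ is homologically equivalent to one of the $W_i$.
\end{enumerate}
\end{theorem}

The $W_i$ may have different Euler characteristics and signatures.
Property (1) by itself is Lazarev's theorem, and the case $k=1$ follows from Zhou's.
The new assertion is that (2) can be achieved for $k\geq 2$.

In highly connected cases this gives classifications up to diffeomorphism.
Write $N_g$ for the connected sum of $g$ copies of $S^n\times S^n$ with an open disk removed.
For $n$ even and an even unimodular lattice $\Lambda$, write $P(\Lambda)$ for the parallelizable manifold, made of a $0$-handle and $n$-handles, with intersection form $\Lambda$.

\begin{corollary}\label{main corollary}
In the following, Stein fillings are counted up to diffeomorphism.
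\begin{enumerate}
\item For every nonempty finite set $\Gamma\subset \Z_{\geq 0}$, there is a contact structure on $S^5$ whose Stein fillings are exactly the $N_g$ with $g\in\Gamma$.
The same holds on $S^{2n-1}$ for odd $n\geq 5$, $n\neq 15,31,63$, if the elements of $\Gamma$ are congruent modulo the order $\nu_n$ of the finite group $\pi_{2n-1}(SO(2n)/U(n))$.
\item Let $n\geq 4$ be even, and let $\Lambda_1,\dots,\Lambda_k$ be positive definite even unimodular lattices of the same rank.
There is a contact homotopy $(2n-1)$-sphere whose Stein fillings are exactly $P(\Lambda_1),\dots,P(\Lambda_k)$.
\item For all $n\geq 3$ and $k\geq 1$, there is a closed contact $(2n-1)$-manifold with exactly $k$ Stein fillings.
\end{enumerate}
\end{corollary}

As in \cite{Oba}, different fillings come from different factorizations of a $4$-braid, acting on the page of an open book by Dehn twists.
To exclude further fillings we need a substitute for Wendl's theorem.
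An unknown filling has a Lefschetz fibration, and hence a directed Fukaya category.
We cannot locate a prescribed vanishing cycle in this fibration, but we can find an exceptional object which behaves like its thimble, and remove it.
What remains is a subcategory, which we call a \textit{virtual filling}.
It still has homology groups and an intersection form.
By the Giroux correspondence of Breen, Honda and Huang \cite{BHH}, the possible values of these invariants depend only on the contact manifold.
Our braid is chosen so that one of two exceptional objects must always exist.
This lets us take the union of the lists of two contact manifolds without creating new members.

Section \ref{section: prelim} recalls what we need about Dehn twists, open books and Lefschetz fibrations, and then develops virtual fillings in Sections \ref{section: directed} and \ref{section: virtual}.
In Section \ref{section: one} we realize lists with one member, and in Section \ref{section: braid} we study the braid.
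Theorem \ref{main theorem} and Corollary \ref{main corollary} are proved in Sections \ref{section: proof} and \ref{section: corollary}.
Section \ref{section: remarks} discusses the hypotheses and ends with a question.

\section{Lefschetz fibrations and open books}\label{section: prelim}

\subsection{Dehn twists}\label{section: twists}\mbox{}

Throughout, $n\geq 3$ and $d:=n-1$, and homology has integer coefficients.
By a \textit{page} we mean a simply connected $2d$-dimensional Weinstein domain $F$ with $c_1(F)=0$.
Symplectomorphisms of $F$ equal the identity near $\del F$ and are considered up to compactly supported Hamiltonian isotopy.
They are composed as maps, and are extended by the identity when handles are attached to $F$.
Lagrangian spheres are parametrized, and Lagrangian disks have Legendrian boundary in $\del F$.

For $u\in H_d(F)$ and $v$ in $H_d(F)$ or $H_d(F,\del F)$, put $(u,v):=(-1)^{d(d+1)/2}\,u\cdot v$.
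For oriented Lagrangians this is the Euler characteristic of Floer cohomology.
The Dehn twist $\tau_S$ along a Lagrangian sphere $S$ satisfies the Picard--Lefschetz formula
\begin{equation}\label{eq: PL}
(\tau_S^{-1})_*u=u-(u,[S])[S], \qquad\text{and}\qquad ([S],[S])=1+(-1)^d.
\end{equation}
We have $\varphi\tau_S\varphi^{-1}=\tau_{\varphi(S)}$, and twists along disjoint spheres commute.
If $L$ and $S$ meet transversely in one point, then $\tau_S^{-1}(L)$ is isotopic to $\tau_L(S)$ and $\tau_L\tau_S\tau_L=\tau_S\tau_L\tau_S$; see \cite[Section 16]{SeiBook}.

Following \cite{EGL}, a union of disjoint Lagrangian spheres is \textit{regular} if, after a Weinstein homotopy, $F$ is obtained from their disk cotangent bundles by attaching handles.
A Lagrangian disk is regular if after such a homotopy it is a cocore.
A symplectomorphism is \textit{of Weinstein type} if the Weinstein structure and its pull-back are joined by a Weinstein homotopy which fixes the symplectic form and is constant near $\del F$.
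These maps form a group, which contains the twists along regular spheres.

We will use the following construction twice.

\begin{construction}\label{construction}
Let $L_1\sqcup\dots\sqcup L_p\subset F$ be a regular union of spheres.
One cotangent fiber of each $L_i$ extends to a cocore of $F$.
The boundary connected sum of these cocores along isotropic arcs is a regular disk $D$ (see \cite[Section 2]{BRW}), which meets each $L_i$ transversely in one point.
Let $F^+:=F\cup h$, where $h$ is a $d$-handle attached along $\del D$.
Let $S$ be the union of $D$ and the core of $h$, let $G$ be the cocore of $h$, and put
$$L_i':=\tau_S^{-1}(L_i).$$
Then $G$ is disjoint from $F$, and $S$ is a regular sphere meeting $G$ transversely in one point.
The spheres $L_i'$ are pairwise disjoint.
Each $L_i'$ is isotopic to $\tau_{L_i}(S)$, which is the union of the regular disk $\tau_{L_i}(D)$ and the core of $h$, and so also meets $G$ transversely in one point.
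\end{construction}

\subsection{Contact open books and Weinstein Lefschetz fibrations}\label{section: openbook}\mbox{}

Let $M(F,\varphi)$ be the contact $(2n-1)$-manifold supported by the open book with page $F$ and monodromy $\varphi$.
The open book is \textit{strongly Weinstein} if $\varphi$ is of Weinstein type.
This is the abstract form of the condition in \cite{BHH} that all pages be Weinstein, with birth-death points allowed.
We use three standard facts \cite{vK, GP, CM}.
\begin{itemize}
\item[(O1)] A Lagrangian sphere $L$ in a page may be taken to be Legendrian.
Attaching a Weinstein $n$-handle along it changes $M(F,\varphi)$ into $M(F,\tau_L\varphi)$.
When handles are attached along spheres $(V_1,\dots,V_m)$ in successive pages, we order them so that the new monodromy is $\tau_{V_1}\cdots\tau_{V_m}\varphi$.
\item[(O2)] Let $F^+$ and $S$ be formed as above from any regular disk $D\subset F$.
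Attaching a subcritical $d$-handle along $\del D$ changes $M(F,\varphi)$ into $M(F^+,\varphi)$, and an $n$-handle along $S$ cancels it.
This pair is attached near the copy of $D$ in a single page.
Thus the \textit{stabilization} $(F^+,\tau_S\varphi)$ supports the same contact manifold as $(F,\varphi)$.
\item[(O3)] The Hurwitz move $(L,S)\to(S,\tau_S^{-1}(L))$ is a Weinstein homotopy.
If $L$ and $S$ meet transversely in one point, it slides the handle of $L$ once over that of $S$.
\end{itemize}
The total space of the \textit{abstract Weinstein Lefschetz fibration} $(F;V_1,\dots,V_m)$ is obtained from $F\times D^2$ by attaching handles along $(V_1,\dots,V_m)$.
Its boundary is $M(F,\tau_{V_1}\cdots\tau_{V_m})$.

We quote the following results.
Part (1) is due to Giroux and Pardon \cite{GP}; see also \cite{BHH}.
Part (2) is due to Breen, Christian, Honda and Huang \cite{BCHH}, and the regularity is recorded in \cite[Section 2.3]{BRW}.
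Part (3) is the main theorem of the preprint \cite{BHH}.

\begin{theorem}\label{thm: Giroux}\mbox{}
\begin{enumerate}
\item Every Weinstein domain is Weinstein homotopic to the total space of a Lefschetz fibration whose boundary open book is strongly Weinstein.
\item Every Legendrian link in a closed contact manifold lies, as a regular Lagrangian, in a page of a strongly Weinstein supporting open book.
\item Any two strongly Weinstein open books supporting the same closed contact manifold are related by stabilizations, destabilizations, conjugations and Weinstein homotopies.
\end{enumerate}
\end{theorem}

All contact manifolds below are simply connected with $c_1=0$.
Since $n\geq 3$, the pages of their open books are then pages in our sense.
We do not distinguish between Stein and Weinstein fillings \cite[Theorem 13.5]{CE}.

\subsection{Homology groups of Lefschetz fibrations and open books}\label{section: homology}\mbox{}

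The group $H_d(F,\del F)$ is generated by the cocores of the $d$-handles, and a class in $H_d(F)$ is determined by its intersection numbers with them.
Let $\var(g):=g-\varphi_*g\in H_d(F)$ be the variation of $g\in H_d(F,\del F)$.
For $Y=M(F,\varphi)$, the exact sequence of the pair $(Y,F)$ reads
\begin{equation}\label{eq: var}
0\to H_n(Y)\to H_d(F,\del F)\xrightarrow{\ \var\ } H_d(F)\to H_d(Y)\to 0,
\end{equation}
where the map from $H_n(Y)$ is intersection with a page.

Let $W$ be the total space of $(F;V_1,\dots,V_m)$.
Define $\del:\Z^m\to H_d(F)$ by $\del e_i=[V_i]$.
Define the Seifert form $\chi$ on $\Z^m$ by $\chi(e_i,e_i)=1$, and by $\chi(e_i,e_j)=([V_i],[V_j])$ and $\chi(e_j,e_i)=0$ for $i<j$.
The handle decomposition gives
$$H_n(W)=\Ker\del,\qquad H_d(W)=H_d(F)/\im\del,\qquad H_j(W)\cong H_j(\del W)\quad (j<d),$$
and $\chi$ restricted to $\Ker\del$ is $(-1)^{n(n+1)/2}$ times the intersection form.
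Let $I(W)$ denote the isomorphism class of the pair consisting of the lattice $(H_n(W),\chi)$ and the group $H_d(W)$.
Two Stein fillings of a contact manifold are homologically equivalent exactly when they have the same invariant $I$.

\subsection{Directed Fukaya categories}\label{section: directed}\mbox{}

Let $\cF(F)$ be the triangulated envelope of the Lagrangian spheres in the $\Z$-graded Fukaya category of $F$ over $\C$ \cite{SeiBook}.
An isomorphism between an object and a sphere is understood up to shift unless a grading is specified.
By \cite[Corollary 17.17]{SeiBook}, $\tau_V(K)$ is isomorphic to the cone $T_VK$ of the evaluation map $\Hom^*(V,K)\otimes V\to K$.
The functor $T_V$ is an autoequivalence.
Its inverse sends $K$, up to shift, to the cone of $K\to\Hom^*(K,V)^\vee\otimes V$.

An \textit{enlargement} of $F$ is a page $F'$ obtained by attaching $d$-handles along a Legendrian link in $\del F$.
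Then $\cF(F)$ is a full subcategory of $\cF(F')$.
By general position, attaching spheres can be moved off one another, off belt spheres, and off the boundary of a given Lagrangian disk.
Hence an enlargement of an enlargement is an enlargement, any two enlargements have a common one, and a Lagrangian disk in $F$ extends to any enlargement.

For a Lagrangian disk $G\subset F$, we write $\widehat G$ for the sphere obtained by attaching a handle along $\del G$ and adding its core.
Each $X\in\cF(F)$ has a class $[X]\in H_d(F)$ which is additive in exact triangles.
It is well defined because $([X],[G])$ is the Euler characteristic of $\Hom^*(X,\widehat G)$ for every cocore $G$.

For spheres $V_1,\dots,V_m\subset F$, let $\cD=\cD(V_1,\dots,V_m)$ be the derived category of their directed $A_\infty$-category \cite[Section 5]{SeiBook}.
It is idempotent complete and has a full exceptional collection $E_1,\dots,E_m$, with $\Hom^*(E_j,E_i)=0$ for $i<j$.
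There is an exact functor
$$\Phi:\cD\to\cF(F),\qquad \Phi E_i=V_i,$$
which is bijective on $\Hom^*(E_i,E_j)$ for $i<j$.
Thus $K_0(\cD)=\Z^m$, with its Euler form $\chi$ and the map $\del[X]:=[\Phi X]$, recovers the data of Section \ref{section: homology}.

The next lemma is Seidel's duality, cf.\ \cite{SeiLef}.
We include a short derivation.

\begin{lemma}\label{lem: duality}
For $X,X'\in\cD$ there is a long exact sequence
$$\cdots\to\Hom^j(X,X')\xrightarrow{\ \Phi\ }\Hom^j(\Phi X,\Phi X')\to\Hom^{d-j}(X',X)^\vee\to\cdots.$$
In particular, $\Phi$ is bijective on $\Hom^*(X,X')$ whenever $\Hom^*(X',X)=0$, and
\begin{equation}\label{eq: symmetry}
\chi(x,y)+(-1)^d\chi(y,x)=(\del x,\del y)\qquad (x,y\in K_0(\cD)).
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathsf B$ be a strictly unital model of the Fukaya category with objects $V_1,\dots,V_m$, and let $\mathsf A\subset\mathsf B$ be the directed subcategory.
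Poincar\'e duality lifts to a quasi-isomorphism of bimodules $\mathsf B\to\mathsf B^\vee[-d]$; see \cite[(12j)]{SeiBook} and \cite{Gan}.
Consider the composite $\mathsf A\to\mathsf B\to\mathsf A^\vee[-d]$.
Its homotopy class is a linear functional on a Hochschild homology group of $\mathsf A$ in nonzero degree.
That group vanishes, because $\mathsf A$ is directed.
So we obtain a bimodule map $\mathsf B/\mathsf A\to\mathsf A^\vee[-d]$, which is a quasi-isomorphism by Poincar\'e duality.
Now evaluate $0\to\mathsf A\to\mathsf B\to\mathsf B/\mathsf A\to0$ on the twisted complexes $X$ and $X'$.
\end{proof}

A triangulated subcategory $\cA\subset\cD$ is \textit{admissible} if its inclusion has both adjoints.
We write $\cA=\langle\cA_1,\cA_2\rangle$ if $\cA$ is generated by $\cA_1$ and $\cA_2$ and $\Hom^*(\cA_2,\cA_1)=0$.
We use the following facts from \cite{BK}.
In such a decomposition, $\cA$ is admissible if and only if $\cA_1$ and $\cA_2$ are.
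An exceptional object $A$ of an admissible subcategory $\cA$ gives a decomposition $\cA=\langle A,{}^\perp A\rangle$, where ${}^\perp A:=\{X\in\cA\mid\Hom^*(X,A)=0\}$.
Cohomological functors of finite type on an admissible subcategory are representable.

Hence, for $\cA$ admissible and $K\in\cF(F)$, there are an object $R_\cA K\in\cA$ and a morphism $\epsilon:\Phi R_\cA K\to K$ such that $f\mapsto\epsilon\circ\Phi f$ is an isomorphism
\begin{equation}\label{eq: adjunction}
\Hom^*(X,R_\cA K)\cong\Hom^*(\Phi X,K)\qquad(X\in\cA).
\end{equation}
Let $T_\cA K$ be the cone of $\epsilon$.
If $\cA$ is generated by one exceptional object $A$, and $\Phi A$ is a sphere $V$, then $T_\cA K\cong T_VK$.
The following is an objectwise form of the factorization of spherical twists in \cite{HLS}.

\begin{lemma}\label{lem: factorization}
If $\cA=\langle\cA_1,\cA_2\rangle$ is admissible, then $T_\cA K\cong T_{\cA_1}T_{\cA_2}K$.
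\end{lemma}

\begin{proof}
Let $X=R_\cA K$, and take the triangle $X_2\to X\to X_1$ with $X_i\in\cA_i$.
Since $\Hom^*(\cA_2,X_1)=0$, we have $X_2=R_{\cA_2}K$.
The octahedral axiom gives a morphism from the triangle $\Phi X_2\to\Phi X\to\Phi X_1$ to the triangle $\Phi X_2\to K\to T_{\cA_2}K$ whose third component has cone $T_\cA K$.

Let $A\in\cA_1$.
The map $\Hom^*(A,X_2)\to\Hom^*(\Phi A,\Phi X_2)$ is bijective by Lemma \ref{lem: duality}, and $\Hom^*(A,X)\to\Hom^*(\Phi A,K)$ is bijective by \eqref{eq: adjunction}.
By the five lemma, so is $\Hom^*(A,X_1)\to\Hom^*(\Phi A,T_{\cA_2}K)$.
Thus $X_1=R_{\cA_1}T_{\cA_2}K$, and the third component above is its counit.
\end{proof}

\subsection{Virtual fillings}\label{section: virtual}\mbox{}

\begin{definition}
A \textit{virtual filling} of $(F,\varphi)$ consists of an enlargement $F'$ of $F$, Lagrangian spheres $V_1,\dots,V_m\subset F'$, and an admissible subcategory $\cA\subset\cD(V_1,\dots,V_m)$, such that
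$$T_\cA K\cong\varphi(K)$$
for every Lagrangian sphere $K$ in every enlargement of $F'$.
\end{definition}

We denote it simply by $\cA$, and we enlarge $F'$ whenever convenient.
In particular, if $F^+$ is an enlargement of $F$ and $\varphi$ is supported in $F$, then $(F,\varphi)$ and $(F^+,\varphi)$ have the same virtual fillings.
By Lemma \ref{lem: factorization}, $\cD(V_1,\dots,V_m)$ is a virtual filling of $(F,\tau_{V_1}\cdots\tau_{V_m})$ for any spheres $V_i\subset F$.
Virtual fillings allow us both to attach and to remove handles.

\begin{lemma}\label{lem: handles}
Let $\cA$ be a virtual filling of $(F,\varphi)$, and let $U\subset F$ be a Lagrangian sphere.
\begin{enumerate}
\item There is a virtual filling $\langle E,\cA\rangle$ of $(F,\tau_U\varphi)$, where $E$ is exceptional and $\Phi E=U$.
\item If $A\in\cA$ is exceptional and $\Phi A\cong U$, then ${}^\perp A$ is a virtual filling of $(F,\tau_U^{-1}\varphi)$.
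\end{enumerate}
\end{lemma}

\begin{proof}
For (1), let $E$ be the first object of $\cD(U,V_1,\dots,V_m)$.
Both claims follow from Lemma \ref{lem: factorization} and the invertibility of $T_U$.
\end{proof}

The next lemma is our source of exceptional objects.

\begin{lemma}\label{lem: key}
Let $G\subset F$ be a Lagrangian disk on which $\varphi$ is the identity.
Let $U_1,\dots,U_p\subset F$, $p\geq0$, be disjoint Lagrangian spheres, each Hamiltonian isotopic to a sphere which meets $G$ transversely in one point.
If $\cA$ is a virtual filling of $(F,\tau_{U_1}\cdots\tau_{U_p}\varphi)$, then
$$R_\cA\widehat G\cong A_1\oplus\dots\oplus A_p,$$
where the $A_i$ are exceptional, $\Hom^*(A_i,A_j)=0$ for $i\neq j$, and $\Phi A_i\cong U_i$.
\end{lemma}

\begin{proof}
Extend $G$ to $F'$ and put $K=\widehat G$.
Let $C$ be the cocore of the handle attached along $\del G$.
The sphere $P=\widehat C$ is disjoint from $F'$ and meets $K$ transversely in one point.

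Grade $U_i$ so that $\Hom^*(U_i,K)=\C$ lies in degree $0$.
Since the $U_i$ are disjoint, $Q=T_{U_1}\cdots T_{U_p}K$ fits into an exact triangle
$$\textstyle\bigoplus_iU_i\to K\xrightarrow{\ x\ }Q.$$
The space $\Hom^*(K,K)$ lies in degrees $0$ and $d$, and $\Hom^*(K,U_i[1])$ lies in degree $d-1\geq1$.
Therefore $\Hom^0(K,Q)=\C x$.
On the other hand $\varphi(K)=K$, so by hypothesis there is an exact triangle
$$\Phi R_\cA K\to K\xrightarrow{\ x'\ }Q[j]$$
for some $j$.
The first terms of both triangles are built from spheres in $F'$.
Hence $x$ and $x'$ both induce isomorphisms on $\Hom^*(P,-)$.
As $\Hom^*(P,K)$ is one-dimensional, this forces $j=0$ and $x'\neq0$.
So $x'$ is a nonzero multiple of $x$, and $\Phi R_\cA K\cong\bigoplus_iU_i$.

By \eqref{eq: adjunction}, $\End^*(R_\cA K)\cong\bigoplus_i\Hom^*(U_i,K)$ has dimension $p$ and lies in degree $0$.
The algebra homomorphism
$$\textstyle\Phi:\End^0(R_\cA K)\to\End^0(\bigoplus_iU_i)=\C\times\dots\times\C$$
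is injective, since the isomorphism \eqref{eq: adjunction} factors through it.
It is therefore bijective.
The $A_i$ are the images of the $p$ primitive idempotents.
\end{proof}

\begin{lemma}\label{lem: identity}
Every virtual filling of $(F,\mathrm{id})$ is zero.
\end{lemma}

\begin{proof}
Let $\cA\subset\cD$ be one.
Lemma \ref{lem: key}, applied in $F'$ with $p=0$, gives $R_\cA\widehat G=0$ for every cocore $G$ of $F'$.
So for $X\in\cA$, the object $\Phi X$ is orthogonal to all cocores.
The cocores generate the wrapped Fukaya category \cite{CDGG}, which contains $\cF(F')$ as a full subcategory.
Hence $\Phi X=0$.

Lemma \ref{lem: duality} now shows that $\Hom^*(X,X')=0$ if and only if $\Hom^*(X',X)=0$, for $X\in\cA$ and $X'\in\cD$.
Thus $\cD$ is the direct sum of $\cA$ and its orthogonal.
Each $E_i$ is indecomposable and $\Phi E_i\neq0$, so $E_i$ lies in the orthogonal.
Since the $E_i$ generate $\cD$, we get $\cA=0$.
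\end{proof}

\begin{lemma}\label{lem: collar}
Let $\cA$ be a virtual filling of $(F,\varphi)$.
\begin{enumerate}
\item The map $\del$ sends $K_0(\cA)$ into $H_d(F)\subset H_d(F')$.
\item For each $g\in H_d(F,\del F)$ there is $r_g\in K_0(\cA)$ such that $\del r_g=\var(g)$ and $\chi(y,r_g)=(\del y,g)$ for all $y\in K_0(\cA)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $G$ be the cocore of a handle of $F'\setminus F$.
Then $R_\cA\widehat G=0$ by Lemma \ref{lem: key}, so $(\del y,[G])=0$ for all $y\in K_0(\cA)$.
These equations define $H_d(F)$ in $H_d(F')$.

(2) By linearity we may assume that $g$ is the class of a cocore $G$ of $F$.
Put $r_g=[R_\cA\widehat G]$.
The second formula follows from \eqref{eq: adjunction}.
The triangle defining $T_\cA\widehat G$ gives $\del r_g=[\widehat G]\pm\varphi_*[\widehat G]$, and the sign is negative because this class lies in $H_d(F)$.
\end{proof}

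For a virtual filling $\cA$ of $(F,\varphi)$, consider $\del:K_0(\cA)\to H_d(F)$.
Let $I(\cA)$ be the isomorphism class of the pair consisting of the lattice $(\Ker\del,\chi)$ and the group $H_d(F)/\im\del$.
Let $\cI(F,\varphi)$ be the set of all such invariants.

\begin{proposition}\label{prop: invariance}
For strongly Weinstein open books, $\cI(F,\varphi)$ depends only on the contact manifold $Y=M(F,\varphi)$.
This set, denoted by $\cI(Y)$, contains $I(W)$ for every Stein filling $W$ of $Y$.
\end{proposition}

\begin{proof}
We check the moves in Theorem \ref{thm: Giroux}(3).
A conjugation or, by Moser's argument, a Weinstein homotopy gives an exact symplectomorphism of the completed pages which is cylindrical at infinity and conjugates the monodromies up to Hamiltonian isotopy.
Such a map transports enlargements and virtual fillings, and preserves $I$.

Next consider a stabilization $(F^+,\tau_S\varphi)$.
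A virtual filling $\cA$ of $(F,\varphi)$ gives a virtual filling $\langle E,\cA\rangle$ of the stabilization, with $\Phi E\cong S$.
Conversely, every virtual filling of the stabilization has this form.
Indeed, Lemma \ref{lem: key} with $p=1$, applied to the cocore of the new handle, provides $E$, and Lemma \ref{lem: handles}(2) provides $\cA$.
We have
$$K_0\langle E,\cA\rangle=\Z[E]\oplus K_0(\cA),\qquad H_d(F^+)=\Z[S]\oplus H_d(F).$$
By Lemma \ref{lem: collar}(1), $\del$ respects these splittings, and $\del[E]=\pm[S]$.
So the two invariants agree.

The last assertion follows from Theorem \ref{thm: Giroux}(1) and Section \ref{section: homology}.
\end{proof}

\section{Construction}\label{section: construction}

\subsection{Lists with one member}\label{section: one}\mbox{}

We first prove a version of Zhou's uniqueness theorem for virtual fillings.
The Weinstein structure we use is an open book form of Lazarev's handle slide construction \cite{LazSimp}.

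\begin{proposition}\label{prop: one}
Let $(M,\eta)$ be as in Theorem \ref{main theorem}, and let $W$ be an almost Stein filling of it.
Then $W$ has a Weinstein structure, in the given homotopy class, for which $\cI(\del W)=\{I(W)\}$.
\end{proposition}

\begin{proof}
Introduce a cancelling pair of handles of indices $n$ and $n+1$ in $W$, and let $Z\subset W$ be the complement of the $(n+1)$-handle.
Thus $Z$ is the union of a subcritical part $Z_0$ and $n$-handles $H_1,\dots,H_p$, where $H_1$ is the new handle.
By Eliashberg's existence theorem \cite[Chapter 13]{CE}, this is the handle decomposition of a Weinstein structure on $Z$ in the induced homotopy class.
By Cieliebak's splitting theorem \cite[Theorem 14.16]{CE}, $\del Z_0=M(F_0,\mathrm{id})$ for some page $F_0$.
By Theorem \ref{thm: Giroux}(2), we may also write $\del Z_0=M(F,\varphi)$, where the attaching spheres $L_1,\dots,L_p$ form a regular union in $F$.
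Apply Construction \ref{construction} to them.

Let $Z_0^+$ be $Z_0$ with a $d$-handle attached along $\del D$.
By (O2), $Z$ is obtained from $Z_0^+$ by attaching handles along $(L_1,\dots,L_p,S)$.
By (O3), we may replace this sequence by $(S,L_1',\dots,L_p')$.
Let $X\subset Z$ be the Weinstein domain obtained by omitting the handle $H_S$ attached along $S$.
Then
$$\del X=M(F^+,\tau_{L_1'}\cdots\tau_{L_p'}\varphi).$$

The cobordism $W\setminus\operatorname{Int}X$ consists of $H_S$ and the $(n+1)$-handle.
In the cellular chain complex the boundary of the latter is $H_1$.
After the slides, the handle along $L_1'$ is $H_1'=H_1\pm H_S$, so that $H_1=H_1'\mp H_S$.
Hence the two handles cancel algebraically.
The cobordism and its ends are simply connected, so it is a product by the $h$-cobordism theorem.
Thus $X$ gives a Weinstein structure on $W$ in the required homotopy class.

It remains to show that all virtual fillings $\cA$ of the above open book have the same invariant, which is then $I(W)$ by Proposition \ref{prop: invariance}.
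By Lemmas \ref{lem: key} and \ref{lem: handles}(2),
$$\cA=\langle A_1,\dots,A_p,\cB\rangle,\qquad \Phi A_i\cong L_i',$$
where $\cB$ is a virtual filling of $(F,\varphi)$.
By Lemma \ref{lem: identity}, the only element of $\cI(\del Z_0)$ is $(0,H_d(F_0))$.
So $\del$ is injective on $K_0(\cB)$, and its cokernel is isomorphic to
$$H_d(F_0)\cong H_d(\del Z_0)\cong H_d(F)/\im\var.$$
By Lemma \ref{lem: collar}(2), $\im\var\subset\del K_0(\cB)$.
A surjection between isomorphic finitely generated abelian groups is injective, so this inclusion is an equality.
Therefore $\del$ identifies $K_0(\cB)$ with $\im\var$, and the Euler form becomes $\chi(u,\var(g))=(u,g)$.
These data do not depend on $\cA$.

Finally, after shifting the $A_i$ we have $\del[A_i]=[L_i']$, and for $y\in K_0(\cB)$,
$$\chi([A_i],[A_j])=\delta_{ij},\qquad\chi(y,[A_i])=0,\qquad\chi([A_i],y)=([L_i'],\del y),$$
the last by \eqref{eq: symmetry}.
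So the triple $(K_0(\cA),\chi,\del)$ does not depend on $\cA$.
\end{proof}

\subsection{A 4-braid with two factorizations}\label{section: braid}\mbox{}

Oba's fillings come from inequivalent quasipositive factorizations of $4$-braids found by Baykur and Van Horn-Morris \cite{BV}.
We use a different braid,
$$\beta:=\sigma_2^{-2}\sigma_1\sigma_3\sigma_2\sigma_1\sigma_3\in B_4.$$
The braid relations give the two factorizations
$$\beta=(\sigma_2^{-2}\sigma_1\sigma_2^{2})(\sigma_2^{-1}\sigma_3\sigma_2)\,\sigma_1=(\sigma_2^{-2}\sigma_3\sigma_2^{2})(\sigma_2^{-1}\sigma_1\sigma_2)\,\sigma_3,$$
and clearly $\sigma_2\beta=(\sigma_2^{-1}\sigma_1\sigma_2)(\sigma_2^{-1}\sigma_3\sigma_2)\,\sigma_1\sigma_3$.

Let $(F,\varphi)$ be a strongly Weinstein open book, and let $L_1\sqcup L_2\subset F$ be a regular union of spheres.
Apply Construction \ref{construction}, and put $L_i'':=\tau_S^{-2}(L_i)$.
Vanishing cycles twisted by the square of a Dehn twist in this way occur in the subflexibilization of Murphy and Siegel \cite{MS}.
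Let $\sigma_1,\sigma_2,\sigma_3$ act on $F^+$ by $\tau_{L_1},\tau_S,\tau_{L_2}$, and let $\psi:=\beta\varphi$.
This map is of Weinstein type, and the identities above become
\begin{align}
\psi&=\tau_{L_1''}\,\tau_{L_2'}\,\tau_{L_1}\varphi=\tau_{L_2''}\,\tau_{L_1'}\,\tau_{L_2}\varphi,\label{eq: two}\\
\tau_S\psi&=\tau_{L_1'}\,\tau_{L_2'}\,(\tau_{L_1}\tau_{L_2}\varphi).\label{eq: plus}
\end{align}
We show that every virtual filling follows one of the two factorizations in \eqref{eq: two}.

\begin{lemma}\label{lem: switch}
Let $\cA$ be a virtual filling of $(F^+,\psi)$.
For $(i,j)=(1,2)$ or for $(i,j)=(2,1)$, there is a decomposition
$$\cA=\langle A'',A',\cB\rangle,$$
where $A''$ and $A'$ are exceptional, $\Phi A''\cong L_i''$, $\Phi A'\cong L_j'$, and $\cB$ is a virtual filling of $(F,\tau_{L_i}\varphi)$.
\end{lemma}

\begin{proof}
Form the virtual filling $\cA^+=\langle E,\cA\rangle$ of $(F^+,\tau_S\psi)$, where $\Phi E=S$.
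By \eqref{eq: plus} and Lemma \ref{lem: key},
$$R_{\cA^+}\widehat G\cong A_1\oplus A_2,$$
where $A_1,A_2$ are exceptional and $\Phi A_i\cong L_i'$.
By \eqref{eq: adjunction},
$$\Hom^*(E,A_1)\oplus\Hom^*(E,A_2)\cong\Hom^*(S,\widehat G),$$
and this space is one-dimensional.
Hence $\Hom^*(E,A_i)=0$ for one index $i$, that is, $(A_i,E)$ is an exceptional pair.

Define its mutation $A''$ by the triangle
$$A''\to A_i\to\Hom^*(A_i,E)^\vee\otimes E.$$
Then $A''$ is exceptional and $\Hom^*(A'',E)=0$, so $A''$ lies in $\cA$.
By Lemma \ref{lem: duality}, $\Phi$ is bijective on $\Hom^*(A_i,E)$.
Therefore $\Phi A''\cong T_S^{-1}L_i'\cong L_i''$.

By Lemma \ref{lem: handles}(2) and \eqref{eq: two}, ${}^\perp A''\subset\cA$ is a virtual filling of $(F^+,\tau_{L_j'}\tau_{L_i}\varphi)$.
Lemma \ref{lem: key} with $p=1$ provides $A'$ in it, and Lemma \ref{lem: handles}(2) then provides $\cB$.
\end{proof}

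\subsection{Proof of Theorem \ref{main theorem}}\label{section: proof}\mbox{}

We now take the union of two lists.
As in \cite{LazMax}, the two contact manifolds are compared by passing to an overtwisted one.

\begin{proposition}\label{prop: union}
Let $Y_1$ and $Y_2$ be closed simply connected contact $(2n-1)$-manifolds with $c_1=0$ which are isomorphic as almost contact manifolds.
There is a contact manifold $Y$, with smoothly trivial Weinstein cobordisms from $Y_1$ and from $Y_2$ to $Y$, such that
$$\cI(Y)\subset\cI(Y_1)\cup\cI(Y_2).$$
\end{proposition}

\begin{proof}
\textit{Step 1: definition of $Y$.}
Let $\tau$ be the twist along the zero section of the disk cotangent bundle $DT^*S^d$, and put $\Sigma_q:=M(DT^*S^d,\tau^q)$.
Then $\Sigma_1$ is the standard contact sphere, $\Sigma_0=S^d\times S^n$ is the boundary of $DT^*S^d\times D^2$, and $\Sigma_{-1}$ is a sphere.
The manifolds $Y_i\#\Sigma_{-1}$ are negative stabilizations, so they are overtwisted \cite{CMP}.
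They are isomorphic as almost contact manifolds, and hence contactomorphic \cite{BEM}.
We identify both with one contact manifold $Y_0$.

For $i=1,2$, let $L_i\subset Y_0$ be the Legendrian sphere given by the zero section in the summand $\Sigma_{-1}$ of $Y_i\#\Sigma_{-1}$.
Both spheres are null-homologous, and generically they are disjoint.
Taking the connected sum of $L_1$ with a small standard Legendrian unknot which links $L_2$ once does not change the Legendrian isotopy class of $L_1$.
It changes the linking number by $\pm1$, with the sign of our choice.
So we may assume that the linking number is zero.

By Theorem \ref{thm: Giroux}(2), $Y_0=M(F,\varphi)$ with $L_1\sqcup L_2$ regular in $F$.
Computing the surgery on $L_i$, and on two parallel copies of $L_i$, in each of the two descriptions of $Y_0$, we obtain
\begin{equation}\label{eq: surgeries}
M(F,\tau_{L_i}\varphi)=Y_i\#(S^d\times S^n),\qquad M(F,\tau_{L_i}^2\varphi)=Y_i.
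\end{equation}
In the first of these manifolds, the sphere $L_i\subset F$ represents $\pm[S^d\times\mathrm{pt}]$.
The other sphere $L_j$ is null-homologous there, because the linking number is zero.
Define
$$Y:=M(F^+,\psi)$$
as in Section \ref{section: braid}.

Write $l_1,l_2,s$ for the classes of $L_1,L_2,S$ in $H_d(F^+)=H_d(F)\oplus\Z s$, oriented so that $(l_1,s)=(l_2,s)=1$.
Note that $(l_1,l_2)=0$.
By \eqref{eq: PL},
\begin{equation}\label{eq: classes}
[L_i']=l_i-s,\qquad[L_i'']=l_i-cs,\qquad\text{where } c=\begin{cases}0&(n\text{ odd}),\\2&(n\text{ even}).\end{cases}
\end{equation}

\textit{Step 2: the cobordisms.}
The construction is symmetric, so we treat $Y_1$.
Attaching a trivial $d$-handle to $Y_1$ gives $Y_1\#(S^d\times S^n)$.
This manifold is supported by $(F,\tau_{L_1}\varphi)$, and hence by its stabilization $(F^+,\tau_{L_2'}\tau_{L_1}\varphi)$ along the disk $\tau_{L_2}(D)$.
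By \eqref{eq: two}, attaching an $n$-handle along $L_1''$ now gives $Y$.

The stabilizing sphere $L_2'$ represents $\pm\var[G]$, so $l_2-s$ vanishes in $H_d(Y_1\#(S^d\times S^n))$.
So does $l_2$, and therefore $[L_1'']=l_1=\pm[S^d\times\mathrm{pt}]$ in this group.
Thus the two handles cancel algebraically.
The cobordism and its ends are simply connected, so it is smoothly trivial.

\textit{Step 3: the virtual fillings.}
Let $\cA$ be a virtual filling of $(F^+,\psi)$.
By symmetry we may assume that Lemma \ref{lem: switch} gives $\cA=\langle A'',A',\cB\rangle$ with $(i,j)=(1,2)$.
Let $\cA_1=\langle E,\cB\rangle$, where $\Phi E=L_1$.
This is a virtual filling of $(F,\tau_{L_1}^2\varphi)$, so $I(\cA_1)\in\cI(Y_1)$ by \eqref{eq: surgeries}.
It suffices to prove that $I(\cA)=I(\cA_1)$.

Shift $A''$ and $A'$ so that $\del[A'']=l_1-cs$ and $\del[A']=l_2-s$.
Put $e:=[A'']-c[A']$ and $e_1:=[E]$.
The coefficient of $s$ in $\del[A']$ is $-1$, so $I(\cA)$ is computed by the restriction
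$$\del:\Z e\oplus K_0(\cB)\to H_d(F),\qquad\del e=l_1-cl_2.$$
Likewise $I(\cA_1)$ is computed by $\Z e_1\oplus K_0(\cB)$, with $\del e_1=l_1$.
For $y\in K_0(\cB)$ we have $\chi(y,e)=0$ and $\chi(e,y)=(\del e,\del y)$, and the same formulas hold for $e_1$.

If $n$ is odd, then $\del e=\del e_1$ and $\chi(e,e)=\chi(e_1,e_1)=1$, and we are done.

Let $n$ be even, so that $(\ ,\ )$ is skew-symmetric.
Then
$$\chi(e,e)=1+4-2(l_1-2s,\,l_2-s)=3.$$
Apply \eqref{eq: var} to $(F,\tau_{L_1}\varphi)$.
Since $L_2$ is null-homologous, there is $g$ with $\var(g)=l_2$.
The class $\pm[\mathrm{pt}\times S^n]$ gives $g_0$ with
$$\var(g_0)=0,\qquad(l_1,g_0)=1,\qquad(l_2,g_0)=0.$$
Using Lemma \ref{lem: collar}(2), put $\gamma:=2r_g+t\,r_{g_0}\in K_0(\cB)$, where $t\in\Z$ will be chosen below.
Then $\del\gamma=2l_2$, so the isomorphism
$$\theta:\Z e_1\oplus K_0(\cB)\to\Z e\oplus K_0(\cB),\qquad\theta(me_1+y)=me+(y+m\gamma),$$
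commutes with $\del$.
It remains to make $\theta$ an isometry on $\Ker\del$.

Let $z=me_1+y$ and $z'=m'e_1+y'$ lie in $\Ker\del$, so that $\del y=-ml_1$ and $\del y'=-m'l_1$.
Since $(u,u)=0$ for all $u$,
$$\chi(z,z')=mm'+\chi(y,y'),\qquad\chi(\theta z,\theta z')=3mm'+\chi(y+m\gamma,\,y'+m'\gamma).$$
Lemma \ref{lem: collar}(2) gives
$$\chi(y,\gamma)=-m\big(2(l_1,g)+t\big),\qquad\chi(\gamma,\gamma)=4(l_2,g).$$
By \eqref{eq: symmetry} and $(l_2,l_1)=0$, we also have $\chi(\gamma,y')=\chi(y',\gamma)$.
Therefore
$$\chi(\theta z,\theta z')-\chi(z,z')=mm'\big(2+4(l_2-l_1,g)-2t\big),$$
which vanishes for $t=1+2(l_2-l_1,g)$.
Hence $I(\cA)=I(\cA_1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main theorem}]
Give each $W_i$ the Weinstein structure of Proposition \ref{prop: one}.
The two ends of a smoothly trivial Weinstein cobordism are isomorphic as almost contact manifolds, so we can apply Proposition \ref{prop: union} $k-1$ times.
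This gives a contact manifold $Y=(M,\xi)$, with $\xi$ homotopic to $\eta$, and smoothly trivial Weinstein cobordisms from each $\del W_i$ to $Y$, such that
$$\cI(Y)\subset\{I(W_1),\dots,I(W_k)\}.$$
Gluing these cobordisms to the $W_i$ proves (1), and Proposition \ref{prop: invariance} proves (2).
\end{proof}

\subsection{Proof of Corollary \ref{main corollary}}\label{section: corollary}\mbox{}

In each case we apply Theorem \ref{main theorem} to a list of $(n-1)$-connected manifolds, and we let $W$ be an arbitrary Stein filling of the resulting contact manifold.
Then $W$ and $\del W$ are simply connected, and the reduced homology of $W$ is free and lies in degree $n$.
So $W$ is made of a $0$-handle and $n$-handles.
By Wall \cite{Wall}, it is determined by its intersection form together with the function $H_n(W)\to\pi_{n-1}(SO(n))$ which records normal bundles of embedded spheres.
If $W$ is parallelizable, this function is determined by the intersection form when $n$ is even or $n=3,7$.
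For the other odd $n$ it amounts to a quadratic refinement $q:H_n(W)\to\Z/2$.

\textit{Proof of (1).}
For $n$ odd, homotopy classes of almost contact structures on $S^{2n-1}$ form the finite group $\pi_{2n-1}(SO(2n)/U(n))$ under connected sum, and this group is trivial for $n=3$ \cite{Mas}.
Regard $N_g$ as the boundary connected sum of $g$ copies of $N_1$ with a fixed almost complex structure.
Its boundary depends only on $g$ modulo $\nu_n$, so Theorem \ref{main theorem} applies to $\{N_g\}_{g\in\Gamma}$.

The filling $W$ has the intersection form of some $N_g$ with $g\in\Gamma$.
It is parallelizable because $\pi_{n-1}(U)=0$.
If $n=3,7$, it follows that $W\cong N_g$.
For the other $n$ under consideration the Kervaire sphere is not standard \cite{HHR}.
Since $\del W=S^{2n-1}$, the Arf invariant of $q$ vanishes, and again $W\cong N_g$.

\textit{Proof of (2).}
Give $P_i:=P(\Lambda_i)$ the almost complex structure defined by a framing.
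We first check that the boundaries are isomorphic as framed manifolds, and hence as almost contact manifolds.
They are diffeomorphic because the signatures agree \cite{KM}.
The closed manifold $P_1\cup-P_i$ is almost parallelizable with signature zero, so it is stably parallelizable \cite{KM}.
Thus $P_1$ and $P_i$ have stable framings which agree on the boundary.
All stable framings of $P_i$ induce the same one on its boundary, because $\pi_n(SO)$ is finite and $\pi_{2n-1}(SO)=\Z$.
So the given framings agree stably on the boundary.
They also have the same Gauss degree, namely the common Euler characteristic of the $P_i$, and so they are homotopic.

Theorem \ref{main theorem} now applies, and $W$ has intersection form $\Lambda_i$ for some $i$.
It remains to show that $W$ is parallelizable.
Put $a=n/2$.
By Bott periodicity it suffices to show that $c_a(W)=0$.
The closed manifold $N=W\cup-P_i$ is stably complex, $(n-1)$-connected, and has signature zero.
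The number $c_n[N]$ is the difference of the Euler characteristics of $W$ and $P_i$, which is zero.
Hence $p_a(N)=c_a(N)^2$, and $p_{a/2}(N)=\pm2c_a(N)$ if $a$ is even.

The coefficient of $p_j$ in the $j$th $L$-polynomial is
$$s_j=(2/\pi)^{2j}\sum_{m\geq1}(-1)^{m-1}m^{-2j},$$
and for $a$ even the coefficient of $p_{a/2}^2$ in the $a$th one is $\frac12(s_{a/2}^2-s_a)$ \cite{Hir}.
So the signature theorem gives $s_a\,c_a^2[N]=0$ for $a$ odd, and $(2s_{a/2}^2-s_a)\,c_a^2[N]=0$ for $a$ even.
The alternating sum lies between $3/4$ and $1$, so both coefficients are positive.
Thus $c_a^2[N]=0$.
The class $c_a(N)$ vanishes on $P_i$ and the form of $W$ is definite, so $c_a(W)=0$.

\textit{Proof of (3).}
For $n$ even, apply (2) to the lattices $E_8^{\oplus2j}\oplus(D_{16}^+)^{\oplus(k-j)}$ with $1\leq j\leq k$.
They are pairwise non-isomorphic because their root systems differ.
For odd $n\neq15,31,63$, apply (1).

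For $n=15,31,63$, apply Theorem \ref{main theorem} to $DT^*S^n\,\natural\,N_{j\nu_n}$ with $1\leq j\leq k$.
Again $W$ is parallelizable.
Its intersection form is the sum of a unimodular form and a radical $\Z r$.
If $q(r)=0$, then $\del W$ is homotopy equivalent to $S^n\times S^{n-1}$, which is false for the unit cotangent bundle of $S^n$ \cite{JW, Ada}.
So $q(r)=1$.
By adding $r$ to members of a symplectic basis of the unimodular part, we can make $q$ vanish on that basis.
Hence $W$ is diffeomorphic to a member of the list.
\qed

\subsection{Remarks on Theorem \ref{main theorem}}\label{section: remarks}\mbox{}

If $M$ is $(n-2)$-connected, its Stein fillings have the homotopy type of wedges of Moore spaces, and (2) determines them up to homotopy equivalence.
This applies to the manifolds of \cite{Oba}.
Thus any finitely many of Oba's fillings of one of these manifolds form, up to homotopy equivalence, the complete list for another contact structure in the same homotopy class.

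The hypotheses $c_1=0$ and $n\geq3$ enter the proof of Lemma \ref{lem: key}, where the $\Z$-grading and the inequality $d-1\geq1$ identify the morphism $x'$.
Simple connectivity is used to apply the $h$-cobordism theorem.
In general we obtain only homological equivalence, because $I(\cA)$ does not record the tangent bundle of a filling.
We also use that the unknown filling has a Lefschetz fibration, so the theorem says nothing about exact fillings which are not Weinstein.

The following is left open.

\begin{question}
Can $\xi$ in Theorem \ref{main theorem} be chosen so that every exact filling is diffeomorphic to one of the $W_i$?
For which infinite sets $\Gamma\subset\Z_{\geq0}$ is there a contact structure on $S^5$ whose Stein fillings are exactly the $N_g$ with $g\in\Gamma$?
\end{question}

\end{document}
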